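# ON THE ORTHOGONALITY OF HECKE EIGENVALUES IN SHORT SUMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ and $g$ be Hecke cusp forms for the modular group, holomorphic or not, with weights or spectral parameters of size at most $T$. We show that
$$\sum_{n\le X}\lambda_f(n)\lambda_g(n)=c(f,g)X+O(X^{1-\delta})$$
for $X\ge T^{1+\eta}$, uniformly in both forms, where $\delta=\delta(\eta)>0$. For a generic pair this range begins at the fourth root of the Rankin–Selberg conductor, while bounds of Weyl strength reach only the cube root. The proof combines a delta-symbol with an estimate for bilinear exponential sums over arithmetic progressions.

## 1. Introduction and statement of results

This paper is concerned with the number of Hecke eigenvalues that must be summed before two cusp forms of large weight or eigenvalue are seen to be orthogonal. Let $f$ and $g$ be Hecke cusp forms for $\mathrm{SL}(2,\mathbb Z)$, with real normalized eigenvalues $\lambda_f(n)$ and $\lambda_g(n)$. If $f$ is a Maass form, we write its Laplace eigenvalue as $\frac14+\kappa_f^2$. If $f$ is holomorphic of weight $k$, we put $\kappa_f=i(k-1)/2$. Throughout,
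$$T=\max(|\kappa_f|,|\kappa_g|),\qquad \Delta=\kappa_f^2-\kappa_g^2 .$$
The sum
$$S(X)=\sum_{n\le X}\lambda_f(n)\lambda_g(n)\tag{1.1}$$
is governed by the Rankin–Selberg function
$$L(s,f\times g)=\zeta(2s)\sum_{n=1}^\infty\lambda_f(n)\lambda_g(n)n^{-s}\qquad(s=\sigma+it,\ \sigma>1).\tag{1.2}$$
This function is entire unless $f=g$. The expected main term of $S(X)$ is therefore $c(f,g)X$, where
$$c(f,f)=L(1,\mathrm{sym}^2f)/\zeta(2),\qquad c(f,g)=0\quad(f\ne g).$$

The analytic conductor of (1.2) at $s=\frac12$ is $C\asymp(|\Delta|+T)^2$, so that $C\asymp T^4$ for a generic pair. The convexity bound reads
$$L(\tfrac12+it,f\times g)\ll (|\Delta|+T)^{1/2}\,T^\varepsilon(1+|t|)^{2};\tag{1.3}$$
see [10, Chapter 5]. We use $\varepsilon$ for arbitrarily small and $A$ for large positive constants, whose values may change from line to line. By (1.3), the main term approximates $S(X)$ with a power saving for all pairs once $X\ge T^{2+\varepsilon}$. The Lindelöf hypothesis for (1.2) would allow $X\ge T^\varepsilon$.

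Shorter ranges than $T^2$ have come from subconvexity, beginning with P. Sarnak [16]. The strongest bounds of this kind have the Weyl shape
$$L(\tfrac12+it,f\times g)\ll T^{2/3+\varepsilon}(1+|t|)^A.\tag{1.4}$$
For fixed $g$ the exponent $2/3$ is due to M. Jutila–Y. Motohashi [12] and Y.-K. Lau–J. Liu–Y. Ye [13]. Recently Z. Wang [17] obtained it at the central point for two varying Maass forms in generic position. Nonlinear twists of (1.1), with $g$ fixed, are studied in [18]. Even if (1.4) were granted for all pairs, it would give cancellation in (1.1) only for $X\ge T^{4/3+\varepsilon}$.

We shall replace the exponent $4/3$ by $1$, with no restriction on the pair.

**THEOREM 1.** *Let $0<\eta\le1$. There is a $\delta=\delta(\eta)>0$ such that*
$$\sum_{n\le X}\lambda_f(n)\lambda_g(n)=c(f,g)X+O_\eta(X^{1-\delta})\qquad(X\ge T^{1+\eta}),\tag{1.5}$$
*uniformly in $f$ and $g$. One may take $\delta=\exp(-c/\eta)$ with an absolute constant $c>0$.*

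For a generic pair the range in (1.5) is $X\ge C^{1/4+\varepsilon}$, the analogue of Burgess's range for character sums. It leads to the following bound near the line $\sigma=1$.

**THEOREM 2.** *Let $f\ne g$, and let $\eta$ and $\delta\le\frac14$ be as in Theorem 1. Then*
$$L(s,f\times g)\ll_{\eta,\varepsilon}|s|\,T^{(1+\eta)(1-\sigma)+\varepsilon}\qquad(1-\tfrac12\delta\le\sigma\le1).\tag{1.6}$$

For comparison, (1.3) gives the exponent $2(1-\sigma)$ for a generic pair, and (1.4) gives $\frac43(1-\sigma)$.

**Corollary.** *Let $f\neq g$.*

(a) *On any set of pairs for which* (1.4) *holds, and for each fixed $\frac12<\sigma<1$, there is a $\delta'>0$ such that*
$$L(s,f\times g)\ll |s|^A\,T^{\frac43(1-\sigma)-\delta'}.$$

(b) *If $C\ge T^{2+\eta}$, then $L(\frac12+it,f\times g)\ll_\eta(1+|t|)^AC^{1/4-\delta'}$ for some $\delta'=\delta'(\eta)>0$.*

Thus the Weyl bound is improved by a power throughout $\frac12<\sigma<1$. We do not improve it on the critical line. For two Maass forms at the central point, part (b) is a theorem of Ye which builds on work of Y. Hu, Ph. Michel and P. Nelson [7]; see [17, §1]. Here it is obtained without an amplifier.

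To prove Theorem 1 we separate $f$ from $g$ by the delta-symbol of W. Duke, J. Friedlander and H. Iwaniec [3], using very small moduli, and we apply the functional equations of the additive twists. The mean value theorem then returns exactly the trivial bound. The dual variables, however, lie in a common arithmetic progression, and Lemma 1 turns this sparseness into a power saving for arbitrary coefficients.

Section 2 contains four lemmas. Theorem 1 is established in Section 3, and Theorem 2 and its corollary in Section 4. Section 5 comments on the range in (1.5).

## 2. The necessary lemmas

We write $e(x)=\mathrm e^{2\pi ix}$. The $\ell^2$-norm of a sequence is $\|\alpha\|$, and $\|w\|_{C^r}$ is the maximum modulus of the derivatives of $w$ of order at most $r$.

**Lemma 1.** *Fix $0<\eta<1$ and two closed squares $\mathcal S,\mathcal S'$ with sides parallel to the axes, $\mathcal S$ lying in the interior of $\mathcal S'$. Put*
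$$j=\lceil1/\eta\rceil,\qquad p=2^{j+2}(j+1)^2,\qquad \delta_0(\eta)=\frac1{4p+2}.$$
*Let $\psi$ be a real smooth function on $\mathcal S'$ whose derivatives of each positive order are $O(1)$, and suppose that on $\mathcal S'$*
$$|\psi_{xy}|\gg1,\qquad \Big|\Big(\frac1{\psi_{xy}}\frac{\partial}{\partial y}\Big)^{j}y\Big|\gg1 .\tag{2.1}$$
*Let $w$ be smooth and supported in $\mathcal S$. Let $Z\ge2$, and let $\mathcal X,\mathcal Y$ be real arithmetic progressions with differences at least $Z^{\eta-1}$. Then, for some $r=r(\eta)$ and all complex $\alpha_x,\beta_y$,*
$$\sum_{x\in\mathcal X}\sum_{y\in\mathcal Y}\alpha_x\beta_y\,w(x,y)\,e(Z\psi(x,y))\ll Z^{\frac12-\delta_0(\eta)}\|w\|_{C^r}\|\alpha\|\,\|\beta\|.\tag{2.2}$$
*The implied constant depends only on $\eta$, the squares and the constants in the hypotheses.*

With $\delta_0=0$ this is a discrete form of L. Hörmander's $L^2$ bound [5], and it has the strength of the double large sieve [1]. The intermediate estimate (2.4) below has the shape of a fractal uncertainty principle (cf. [2]). The use of a high power of the operator, followed by Weyl differencing in many variables, has a precedent in the study of averages on nilpotent groups [8].

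**Proof.** We may suppose that $Z$ is large and that $\|w\|_{C^r}\le1$, with $r$ large in terms of $\eta$.

*Passage to an integral operator.* As in P. X. Gallagher's proof of the large sieve [4], we use the identity
$$G(x)=Z\int_x^{x+1/Z}\Big\{G(u)-\big(1-Z(u-x)\big)Z^{-1}G'(u)\Big\}\,du$$
in both variables. It expresses the sum in (2.2) as a sum of four integrals
$$Z^2\iint a(x)\,b(y)\,w_1(x,y)\,e(Z\psi(x,y))\,dx\,dy .$$
Here $a$ is supported on $\mathcal X^*=\mathcal X+[0,1/Z]$ and has $L^2$-norm at most $Z^{-1/2}\|\alpha\|$. The same holds for $b$, with $\mathcal Y^*$ and $\beta$. The function $w_1$ is supported in $\mathcal S$ and has bounded derivatives up to order $r-2$. We rename it $w$ and define
$$(Wb)(x)=Z^{1/2}\int w(x,y)\,e(Z\psi(x,y))\,b(y)\,dy .\tag{2.3}$$
It suffices to prove that, in the operator norm on $L^2(\mathbb R)$,
$$\|\mathbf 1_{\mathcal X^*}W\mathbf 1_{\mathcal Y^*}\|\ll Z^{-\delta_0(\eta)}.\tag{2.4}$$

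Define $H,K,\tau,s$ by
$$H=Z^{1/(4(j+1)^2)},\qquad K=H^{j+1},\qquad Zs^{j+1}=\tau=H^{-j-1/2}.$$
Then $H^{-1}Z^{-1/(j+1)}\le s\le Z^{-1/(j+1)}$, and hence
$$s\ge Z^{-1/j}\ge Z^{-\eta},\qquad H^jKs\le Z^{-1/(2j+2)}.\tag{2.5}$$
By the first inequality we may subdivide the progressions so that
$$\mathcal X\subset x^*+(s_1Z)^{-1}\mathbb Z,\qquad \mathcal Y\subset y^*+(s_2Z)^{-1}\mathbb Z,\qquad s_1,s_2\in[\tfrac12s,s].$$

Fix an even smooth function $\omega$ supported in $[-1,1]$, with integral $1$ and non-negative Fourier transform. Put
$$F_1(x)=\frac1H\sum_k\omega\Big(\frac kH\Big)e\big(ks_1Z(x-x^*)\big),\qquad F_2(y)=\frac1K\sum_l\omega\Big(\frac lK\Big)e\big(ls_2Z(y-y^*)\big).$$
These functions are bounded, and by Poisson summation they are non-negative. Since $Ks=o(1)$, Poisson summation also gives $F_1\ge\frac12$ on $\mathcal X^*$ and $F_2\ge\frac12$ on $\mathcal Y^*$. The left side of (2.4) is therefore at most $2\|B\|$, where $B=F_1^{1/2}WF_2^{1/2}$. Moreover
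$$\|B\|^{2p+1}=\|(BB^*)^pB\|\ll\|(WF_2W^*F_1)^pW\| .$$
The last operator has a kernel $\mathcal K(x_0,y_{p+1})$ supported in $\mathcal S$. Thus (2.4) will follow from
$$\mathcal K(x_0,y_{p+1})\ll Z^{-1/2}.\tag{2.6}$$

*Evaluation of the kernel.* Fix $(x_0,y_{p+1})\in\mathcal S$. We have
$$\mathcal K=Z^{p+\frac12}\int w(x_p,y_{p+1})\prod_{i=1}^p\Big\{w(x_{i-1},y_i)\,\overline{w(x_i,y_i)}\,F_1(x_i)F_2(y_i)\Big\}\,e(Z\Psi)\,d\mathbf x\,d\mathbf y,$$
where $\mathbf x=(x_1,\dots,x_p)$, $\mathbf y=(y_1,\dots,y_p)$ and
$$\Psi=\sum_{i=1}^p\big(\psi(x_{i-1},y_i)-\psi(x_i,y_i)\big)+\psi(x_p,y_{p+1}).$$
Expand each factor $F_1$ and $F_2$. The term indexed by $\mathbf k,\mathbf l\in\mathbb Z^p$ has the phase $Z(\Psi+\mathbf u\cdot\mathbf x+\mathbf v\cdot\mathbf y)$, where $\mathbf u=s_1\mathbf k$ and $\mathbf v=s_2\mathbf l$ are $O(Ks)$. Its critical points satisfy
$$\begin{aligned}\psi_y(x_i,y_i)-\psi_y(x_{i-1},y_i)&=v_i,\\ \psi_x(x_i,y_i)-\psi_x(x_i,y_{i+1})&=u_i\end{aligned}\qquad(1\le i\le p).\tag{2.7}$$

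Since $|\psi_{xy}|\asymp1$, we have
$$|\partial\Psi/\partial y_i|\asymp|x_i-x_{i-1}|,\qquad |\partial\Psi/\partial x_i|\asymp|y_i-y_{i+1}|.$$
Hence $|\nabla\Psi|$ is comparable to the distance from the point $P_0$ at which all $x_i=x_0$ and all $y_i=y_{p+1}$. In particular $P_0$ is the only critical point of $\Psi$, and it is uniformly non-degenerate.

For small $\mathbf u,\mathbf v$ the system (2.7) consequently has a unique solution $x_i(\mathbf u,\mathbf v),y_i(\mathbf u,\mathbf v)$. It lies near $P_0$ and has bounded derivatives in $\mathbf u,\mathbf v$. Let $\Phi(\mathbf u,\mathbf v)$ be the critical value of $\Psi+\mathbf u\cdot\mathbf x+\mathbf v\cdot\mathbf y$. Stationary phase in $2p$ variables [6, Theorems 7.7.1 and 7.7.6] gives
$$\mathcal K=Z^{1/2}\big(\Sigma+O(Z^{-1})\big),\tag{2.8}$$
where
$$\Sigma=\frac1{(HK)^p}\sum_{\mathbf k,\mathbf l}a_0(\mathbf u,\mathbf v)\,e(Z\Phi(\mathbf u,\mathbf v))\prod_{i=1}^p\omega\Big(\frac{k_i}H\Big)\omega\Big(\frac{l_i}K\Big)e(-Zu_ix^*-Zv_iy^*).$$
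The leading amplitude $a_0$ has bounded derivatives up to order $r-2$.

We have $\partial\Phi/\partial v_i=y_i(\mathbf u,\mathbf v)$. When $\mathbf v=\mathbf 0$, the first line of (2.7) forces $x_i=x_0$ for all $i$. The second line then gives
$$y_i(\mathbf u,\mathbf 0)=\Lambda(\xi+u_i+\dots+u_p),\tag{2.9}$$
where $\Lambda$ is the inverse function of $y\mapsto\psi_x(x_0,y)$ and $\xi=\psi_x(x_0,y_{p+1})$. The second condition in (2.1) says that $|\Lambda^{(j)}(\xi)|\gg1$.

*Differencing.* Make the unimodular change of variables $n_i=k_i+\dots+k_p$, and denote the summand of $\Sigma$ by $G(\mathbf n,\mathbf l)$. It is bounded, and it vanishes unless $\mathbf n=O(H)$ and $\mathbf l=O(K)$.

For $\mathbf h^1,\dots,\mathbf h^j\in\mathbb Z^p$, let $G_{\mathbf h}(\mathbf n,\mathbf l)$ be the product of the $2^j$ values
$$G\Big(\mathbf n+\sum_{\nu\in I}\mathbf h^\nu,\ \mathbf l\Big),\qquad I\subset\{1,\dots,j\},$$
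where those with $|I|$ odd are conjugated. Hölder's inequality in $\mathbf l$ and $j$ Weyl differencings in $\mathbf n$ yield
$$|\Sigma|^{2^j}\ll H^{-(j+1)p}\sum_{\mathbf n,\mathbf h^1,\dots,\mathbf h^j=O(H)}\Big|K^{-p}\sum_{\mathbf l}G_{\mathbf h}(\mathbf n,\mathbf l)\Big|.\tag{2.10}$$
There are $O(H^{jp})$ choices of $\mathbf n,\mathbf h^1,\dots,\mathbf h^j$ such that $h_i^1\cdots h_i^j=0$ for every $i$. They contribute $O(H^{-p})$ to (2.10).

For any other choice, fix an $i$ with $h_i^1\cdots h_i^j\ne0$ and sum over $l_i$ alone. The factors $e(-Zv_iy^*)$ have cancelled. The sum therefore has the form
$$\sum_{l}b_0(l/K)\,e(\theta(l)),$$
where $b_0$ is supported in $[-1,1]$ and has bounded derivatives up to order $r-2$, and $\pm\theta$ is the $j$-fold difference of $Z\Phi$ with respect to $\mathbf n$.

Regard $y_i$ as a function of $s_1\mathbf n$ and $\mathbf v$. By (2.9), at $\mathbf v=\mathbf 0$ it depends on $s_1n_i$ only. Its derivatives of order $j$ differ by $O(Ks)$ from their values at the origin. Hence
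$$\theta'(l)=\pm Zs_2s_1^j\Big\{\Lambda^{(j)}(\xi)\,h_i^1\cdots h_i^j+O(H^jKs)\Big\}.$$
By (2.5) the error term in braces is $o(1)$, so
$$H^{1/2}K^{-1}=\tau\ll|\theta'(l)|\ll\tau H^j=H^{-1/2}.$$
In the same way $\theta^{(\nu)}(l)\ll\tau H^js^{\nu-1}\ll\tau K^{1-\nu}$ for $\nu\ge2$.

Poisson summation turns the sum over $l$ into
$$K\sum_{m\in\mathbb Z}\int b_0(x)\,e\big(\theta(Kx)-mKx\big)\,dx .$$
The first derivative of the phase is $\gg H^{1/2}$ in modulus for $m=0$, and $\gg K|m|$ otherwise. Its higher derivatives are $O(H^{1/2})$. Repeated integration by parts bounds the whole expression by $O(KH^{-p})$.

Thus (2.10) gives $\Sigma\ll H^{-p/2^j}=Z^{-1}$. With (2.8) this proves (2.6), and the lemma. $\square$

**Lemma 2.** *Fix $0<\eta<1$. Let $U\ge2$ and $U^\eta\le Z\le U^{1-\eta}$. Let $\varphi$ be a real smooth function on $[\frac12,3]$ such that, for one choice of sign,*
$$\frac{d^\nu}{dx^\nu}\Big(\varphi(x)\mp\frac1x\Big)\ll_\nu U^{-\eta}\qquad(\nu\ge1).$$
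*Let $G$ be supported in $[1,2]$, with $G^{(\nu)}\ll_\nu1$ for $\nu\geq0$. Let*
$$\mathcal A(t)=\sum_{m\le M}\alpha_mm^{it},\qquad \mathcal B(t)=\sum_{n\le M}\beta_nn^{it},$$
*where each of $\alpha,\beta$ is supported on a single residue class modulo $b$, and $M/b\le U^{1-\eta}$. Then*
$$\int G\Big(\frac tU\Big)\,e\Big(Z\varphi\Big(\frac tU\Big)\Big)\,\mathcal A(t)\,\overline{\mathcal B(t)}\,dt\ll U^{1-\eta\delta_0(\eta)}\|\alpha\|\,\|\beta\| .\tag{2.11}$$

**Proof.** We may suppose that $U$ is large. After complex conjugation we may also suppose that the upper sign holds. Put $\rho=2\pi Z/U$. The integral equals
$$U\sum_{m,n}\alpha_m\overline{\beta_n}\,I\Big(\frac1\rho\log\frac mn\Big),\qquad I(z)=\int G(x)\,e\big(Z(\varphi(x)+xz)\big)\,dx .$$

For $z\notin[\frac18,3]$, integration by parts gives $I(z)\ll Z^{-A}$. For $z\in[\frac18,3]$ there is one stationary point, namely $z^{-1/2}+O(U^{-\eta})$, and it is non-degenerate. The full stationary phase expansion [6, Theorem 7.7.6] therefore gives, for all real $z$,
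$$I(z)=Z^{-1/2}w(z)\,e(Z\chi(z))+O(Z^{-A}).$$
Here $w$ is supported in $[\frac15,2]$ and has bounded derivatives. On $[\frac18,3]$, every derivative of positive order of $\chi(z)-2\sqrt z$ is $O(U^{-\eta})$. The error term is negligible, because $Z\ge U^\eta$ and each sequence has $O(U)$ terms.

Cut the ranges of $\log m$ and $\log n$ into intervals of length $\rho/100$. By the support of $w$, each interval for one variable interacts with $O(1)$ intervals for the other. Consider an interacting pair with left endpoints $\log m_0$ and $\log n_0$, and put
$$x=\frac{m-m_0}{\rho m_0},\qquad y=\frac{n-n_0}{\rho n_0},\qquad z_0=\frac1\rho\log\frac{m_0}{n_0}.$$
Take $\mathcal S=[-\frac2{100},\frac2{100}]^2$ and $\mathcal S'=[-\frac3{100},\frac3{100}]^2$. We insert a fixed smooth cut-off which is supported in $\mathcal S$ and equals $1$ at all the points $(x,y)$ that occur. The phase is
$$\psi(x,y)=\chi\Big(z_0+\frac1\rho\log\frac{1+\rho x}{1+\rho y}\Big).$$
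On $\mathcal S'$ its derivatives differ by $O(U^{-\eta})$ from those of $2\sqrt{z_0+x-y}$.

For this model phase the mixed derivative is $\frac12(z_0+x-y)^{-3/2}$. If $\xi$ denotes its $x$-derivative, then $y=z_0+x-\xi^{-2}$, and no derivative of this expression in $\xi$ vanishes. Hence $\psi$ satisfies (2.1) for large $U$.

Finally, $x$ and $y$ run over arithmetic progressions with differences at least
$$\frac b{\rho M}\ge\frac{U^\eta}{2\pi Z}\ge Z^{\eta-1}.$$
We apply Lemma 1 to each pair of intervals and sum by Cauchy's inequality. The result is $O(UZ^{-\delta_0(\eta)}\|\alpha\|\,\|\beta\|)$, which implies (2.11). $\square$

We next recall the facts about cusp forms that will be needed. First,
$$\sum_{n\le x}\lambda_f(n)^2\ll x^{1+\varepsilon}|\kappa_f|^\varepsilon,\qquad c(f,f)\ll|\kappa_f|^\varepsilon .\tag{2.12}$$
For Maass forms this is due to H. Iwaniec [9, Chapter 8]. For holomorphic forms it is a standard consequence of Deligne's bound.

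Second, let $(a,q)=1$ and $a\bar a\equiv1\pmod q$. The series $D_f(s,a/q)=\sum_n\lambda_f(n)e(na/q)n^{-s}$ continues to an entire function of polynomial growth in vertical strips, and
$$D_f\Big(s,\frac aq\Big)=q^{1-2s}\sum_\pm\gamma_f^\pm(s)\,D_f\Big(1-s,\pm\frac{\bar a}q\Big).\tag{2.13}$$
For a holomorphic form of weight $k$ (see [11, Chapter 1]),
$$\gamma_f^+(s)=0,\qquad\gamma_f^-(s)=i^k(2\pi)^{2s-1}\frac{\Gamma(\frac{k+1}2-s)}{\Gamma(\frac{k-1}2+s)} .$$
For a Maass form of parity $\epsilon_f$ (see [14]), $\gamma_f^+(s)$ and $\gamma_f^-(s)$ are obtained by multiplying
$$2(2\pi)^{2s-2}\,\Gamma(1-s+i\kappa_f)\,\Gamma(1-s-i\kappa_f)$$
by $\epsilon_f\cosh\pi\kappa_f$ and by $-\cos\pi s$, respectively.

In both cases $|\gamma_f^+|^2+|\gamma_f^-|^2=1$ on the critical line, and $\gamma_f^\pm(\bar s)=\overline{\gamma_f^\pm(s)}$. For $y\ge2T$, Stirling's formula gives
$$\gamma_f^+(\tfrac12+iy)\ll\mathrm e^{-y},\qquad\gamma_f^-(\tfrac12+iy)=\mathrm e^{-i\theta_f(y)}+O(\mathrm e^{-y}),\tag{2.14}$$
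where $\theta_f$ is real and
$$\frac{d^\nu}{dy^\nu}\Big(\theta_f'(y)-\log\frac{y^2-\kappa_f^2}{4\pi^2}\Big)\ll_\nu y^{-2-\nu}\qquad(\nu\ge0).\tag{2.15}$$
To obtain (2.15), use $\frac{\Gamma'}{\Gamma}(\frac12+z)=\log z+O(|z|^{-2})$ and its derivatives. Take $z=i(y\pm\kappa_f)$ for a Maass form, and $z=\frac{k-1}2+iy$ for a holomorphic form.

Fix a smooth function $\Omega$ supported in $[\frac13,4]$ and equal to $1$ on $[\frac12,3]$, and let $\widetilde\Omega$ be its Mellin transform. Put
$$P_f(t,\alpha)=\sum_n\lambda_f(n)\,e(n\alpha)\,n^{-\frac12-it}\,\Omega(n/X).$$

**Lemma 3.** *Let $T\le X$, and let $Y=X^\beta$ with $\beta>0$ fixed. If $(a,q)=1$ and $Yq^2(T+|t|)^2X^{-1}\le M\le X$, then*
$$\begin{aligned}P_f\Big(t,\frac aq\Big)=\frac1{2\pi}\sum_\pm\int_{-Y}^Y&\widetilde\Omega(iw)\,X^{iw}q^{-2i(t+w)}\,\gamma_f^\pm(\tfrac12+it+iw)\\&\times\sum_{m\le M}\lambda_f(m)\,e\Big(\pm\frac{m\bar a}q\Big)m^{-\frac12+it+iw}\,dw+O(X^{-A}).\end{aligned}\tag{2.16}$$

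**Proof.** By Mellin inversion,
$$P_f\Big(t,\frac aq\Big)=\frac1{2\pi i}\int_{(2)}\widetilde\Omega(z)X^zD_f\Big(\frac12+it+z,\frac aq\Big)\,dz .$$
Move the contour to $\Re z=-R$, where $R$ is a large constant. Apply (2.13) and expand the dual series. On this line
$$\gamma_f^\pm(\tfrac12+it+z)\ll(T+|t|+|z|)^{2R}.$$
By (2.12), the terms with $m>M$ contribute
$$\ll X\Big(\frac{q^2(T+|t|)^2}{XM}\Big)^R\le XY^{-R}.$$
In the remaining terms we return to $\Re z=0$, which crosses no pole. The rapid decay of $\widetilde\Omega$ allows us to truncate at $|\Im z|=Y$. $\square$

**Lemma 4.** *Let $Y\geq1$, and let $V$ be supported in $[1,2]$ with $V^{(\nu)}\ll_\nu Y^\nu$ for $\nu\geq0$. Then*
$$\sum_n\lambda_f(n)\lambda_g(n)V\Big(\frac nX\Big)=c(f,g)X\int V(x)\,dx+O\big(Y^4T^\varepsilon X^{1/2}(|\Delta|+T)^{1/2}\big).\tag{2.17}$$

**Proof.** The sum equals
$$\frac1{2\pi i}\int_{(2)}\widetilde V(s)\,X^s\,\frac{L(s,f\times g)}{\zeta(2s)}\,ds .$$
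Move the contour to $\sigma=\frac12$. The residue at $s=1$ is the main term. On the new line we use (1.3), together with $\widetilde V(s)\ll(Y/|s|)^4$ and $1/\zeta(1+2it)\ll\log(2+|t|)$. $\square$

## 3. The proof of Theorem 1

We may suppose that $X$ is large in terms of $\eta$. Put
$$\vartheta=\frac{\eta}{4(1+\eta)},\qquad\eta_1=\frac\vartheta4,\qquad\delta_1=\frac13\eta_1\delta_0(\eta_1),\qquad Q=X^\vartheta,\qquad Y=X^{\delta_1/11}.$$
Then $Y\le Q^{1/30}$, and the hypothesis $X\ge T^{1+\eta}$ means that
$$T\le XQ^{-4}.\tag{3.1}$$
We first show that, for $V$ as in Lemma 4,
$$S_V:=\sum_n\lambda_f(n)\lambda_g(n)V\Big(\frac nX\Big)=c(f,g)X\int V(x)\,dx+O(Y^9X^{1-\delta_1}).\tag{3.2}$$
The argument is equally valid when $Y$ is replaced by any larger fixed power of $X$ not exceeding $Q^{1/30}$.

If $|\Delta|\le XQ^{-1/2}$, then (3.2) follows from Lemma 4 and (3.1). We may therefore assume that
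$$|\Delta|>XQ^{-1/2}.\tag{3.3}$$
In particular $f\ne g$, and there is no main term.

*Separation of the two forms.* Fix a non-zero smooth function $w_0\ge0$ supported in $[1,2]$. Define $c_Q\asymp1$ by $c_QQ^{-1}\sum_dw_0(d/Q)=1$. Fix also a smooth function $w_1$ supported in $[-1,1]$ with $w_1(0)=1$. Following [3], for every integer $h$ we have
$$\mathbf 1_{h=0}=\frac{c_Q}Q\,w_1\Big(\frac h{Q^2}\Big)\sum_{d\mid h}\Big\{w_0\Big(\frac dQ\Big)-w_0\Big(\frac{|h|}{dQ}\Big)\Big\},$$
since complementary divisors cancel when $h\neq0$. Only $d\le2Q$ contribute. Detecting $d\mid h$ by additive characters, we obtain
$$\mathbf 1_{h=0}=\sum_{d\le2Q}\frac1{dQ}\,k_d\Big(\frac h{dQ}\Big)\sum_{q\mid d}\ \sum_{\substack{a\bmod q\\(a,q)=1}}e\Big(\frac{ah}q\Big),\tag{3.4}$$
where
$$k_d(x)=c_Q\,w_1(xd/Q)\big(w_0(d/Q)-w_0(|x|)\big).$$
The functions $k_d$ are supported in $[-2,2]$, and their derivatives are bounded uniformly in $d$.

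Write $S_V$ as the sum of $\lambda_f(m)\lambda_g(n)\Omega(m/X)\Omega(n/X)V(n/X)$ over $m=n$, and insert (3.4) with $h=m-n$. Put
$$U_d=\frac X{dQ},\qquad n=X\mathrm e^y,\qquad m=n\,\mathrm e^{z/U_d}.$$
Then
$$k_d\Big(\frac{m-n}{dQ}\Big)V\Big(\frac nX\Big)=\frac X{\sqrt{mn}}\,E_d(z,y),$$
where
$$E_d(z,y)=k_d\big(U_d\,\mathrm e^y(\mathrm e^{z/U_d}-1)\big)\,\mathrm e^{y+z/(2U_d)}\,V(\mathrm e^y).$$
This function is supported in a fixed compact set, and $\partial_z^\mu\partial_y^\nu E_d\ll Y^\nu$. Hence
$$E_d(z,y)=\iint\widehat E_d(x,v)\,\mathrm e^{-ixz+ivy}\,dx\,dv,$$
with
$$\partial_x^\mu\widehat E_d(x,v)\ll_{\mu,A}(1+|x|)^{-A}(1+|v|/Y)^{-A}.\tag{3.5}$$
On setting $x=t/U_d$ we arrive at the identity
$$S_V=\sum_{d\le2Q}\sum_{q\mid d}\iint\widehat E_d\Big(\frac t{U_d},v\Big)X^{-iv}\sum_{\substack{a\bmod q\\(a,q)=1}}P_f\Big(t,\frac aq\Big)\overline{P_g\Big(t+v,\frac aq\Big)}\,dt\,dv .\tag{3.6}$$

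*The dual sums.* By (3.5) we may restrict $v$ to $|v|\le Y^2$, with a negligible error. We may likewise replace $\widehat E_d(t/U_d,v)$ by its product $G_0(t)$ with a smooth cut-off to $|t|\le YU_d$. Since $T\le U_d$, Lemma 3 applies to both factors in (3.6) with
$$M=\frac{Y^4q^2U_d^2}{X}\le\frac{Y^4qU_d}Q .\tag{3.7}$$

The powers $q^{-2it}$ and $q^{2it}$ cancel. The sum over $a$ becomes a Ramanujan sum, which we evaluate by
$$\sum_{(a,q)=1}e(\bar ah/q)=\sum_{b\mid(q,h)}\mu(q/b)\,b .$$
The integrations over $v$ and over the two variables from (2.16) have total weight $O(Y^2)$. Therefore
$$S_V\ll1+Y^2\sum_{d\le2Q}\sum_{q\mid d}\sum_{b\mid q}\sup|J|,\tag{3.8}$$
where
$$J=b\sum_{r\bmod b}\int G_0(t)\,\gamma_f^{\epsilon_1}(\tfrac12+it+iw)\,\overline{\gamma_g^{\epsilon_2}(\tfrac12+it+iw')}\,\mathcal A_r(t)\,\overline{\mathcal B_r(t)}\,dt .$$
The supremum is over $v$, the signs $\epsilon_1,\epsilon_2$, and $|w|,|w'|\le2Y^2$. The polynomials are
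$$\mathcal A_r(t)=\sum_{\substack{m\le M\\\epsilon_1m\equiv r\ (b)}}\alpha_mm^{it},\qquad\mathcal B_r(t)=\sum_{\substack{n\le M\\\epsilon_2n\equiv r\ (b)}}\beta_nn^{it},$$
with $\alpha_m=\lambda_f(m)m^{-1/2+iw}$ and $\beta_n=\lambda_g(n)n^{-1/2+iw'}$. By (2.12) we have $\|\alpha\|,\|\beta\|\ll Y$.

We shall prove that
$$J\ll Y^6\,qU_d\,X^{-\delta_1}.\tag{3.9}$$
Since $qU_d\le X/Q$ and there are $O(Q\log^2Q)$ triples $d,q,b$, this gives (3.2).

*Small moduli and small frequencies.* Within one residue class modulo $b$, the numbers $\log m$ with $m\le M$ are at least $b/M$ apart. Recall that
$$\int_{-U}^U\Big|\sum_mc_m\mathrm e^{i\omega_mt}\Big|^2dt\ll(U+D^{-1})\sum_m|c_m|^2$$
whenever the real numbers $\omega_m$ are at least $D$ apart [15]. By this and Cauchy's inequality, the range $|t|\le U$ contributes
$$\ll(bU+M)Y^2\tag{3.10}$$
to $J$.

In view of (3.7), this proves (3.9) when $b\le qQ^{-1/4}$. For every $b$, it also shows that the range $|t|\le2U_dQ^{-1/4}$ makes an admissible contribution.

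*The main range.* Let now $b>qQ^{-1/4}$. By a smooth partition of unity, it remains to treat $O(\log X)$ integrals in which $G_0(t)$ is replaced by $G(\pm t/U)$, where
$$U_dQ^{-1/4}\le U\le YU_d .$$
Here $G$ is supported in $[1,2]$, and its derivatives are bounded by (3.5). Complex conjugation reduces us to positive $t$. We have
$$X^{1/3}\le\tfrac12XQ^{-9/4}\le U\le XYQ^{-1},\qquad T/U\le2Q^{-7/4}.\tag{3.11}$$

By (2.14) the integral is negligible unless both signs $\epsilon_1,\epsilon_2$ are negative. In that case the product of the gamma factors may be replaced by $\mathrm e^{i\Theta(t)}$, where
$$\Theta(t)=\theta_g(t+w')-\theta_f(t+w).$$
We use (2.15) and the formula
$$\log\frac{t^2-\kappa_g^2}{t^2-\kappa_f^2}=\int_{\kappa_g^2}^{\kappa_f^2}\frac{du}{t^2-u}.$$
For $\frac12U\le t\le3U$ and $\nu\ge0$ they give
$$\frac{d^\nu}{dt^\nu}\Big(\Theta'(t)-\frac\Delta{t^2}\Big)\ll_\nu U^{-\nu}\Big(\frac{|\Delta|T^2}{U^4}+\frac{Y^2}U\Big).$$
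Define $Z=|\Delta|/(2\pi U)$ and $\varphi(x)=\Theta(Ux)/(2\pi Z)$. Then on $[\frac12,3]$
$$\frac{d^\nu}{dx^\nu}\Big(\varphi(x)+\frac{\operatorname{sgn}\Delta}x\Big)\ll_\nu\frac{T^2}{U^2}+\frac{Y^2}Z\qquad(\nu\ge1).$$

From (3.3), (3.7) and (3.11) we obtain
$$Z\ge\frac{Q^{1/2}}{2\pi Y}\ge Q^{1/3},\qquad\frac ZU\ll\frac{T^2}{U^2}\ll Q^{-7/2},$$
$$\frac{Y^2}Z\le Q^{-1/4},\qquad\frac M{bU}\le\frac{Y^4}{Q^{1/2}}\le Q^{-1/3}.$$
Since $U^{\eta_1}\le Q^{1/4}$, all the hypotheses of Lemma 2 hold with $\eta_1$ in place of $\eta$. We apply that lemma to each residue $r$ and sum by Cauchy's inequality. The contribution to $J$ is
$$\ll b\,U^{1-3\delta_1}Y^2\ll Y^3\,qU_d\,X^{-\delta_1}.$$
This proves (3.9), and with it (3.2).

*Removal of the smoothing.* From now on let $\delta_1$ and $Y=X^{\delta_1/11}$ be the parameters belonging to $\eta/2$. For $X/(4Y)\le X'\le X$ we have $X'\ge T^{1+\eta/2}$. Thus (3.2) is available at the scale $X'$, with error $O(Y^{10}X^{1-\delta_1})$. The additional factor $Y$ allows for the change of scale.

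Approximate the characteristic function of $(0,X]$ by a sum of $O(\log X)$ functions $V(n/X')$ of this type. We can arrange that the difference is bounded and is supported on
$$n\le X/Y\qquad\text{and}\qquad X-X/Y\le n\le X.$$
The first range contributes $O(X^{1+\varepsilon}/Y)$, by Cauchy's inequality and (2.12).

In the second range we use $2|\lambda_f(n)\lambda_g(n)|\le\lambda_f(n)^2+\lambda_g(n)^2$. We then apply (3.2) to the pairs $(f,f)$ and $(g,g)$, with a smooth majorant whose integral is $O(1/Y)$. Altogether,
$$S(X)=c(f,g)X+O\big(X^{1+\varepsilon}Y^{-1}+Y^{10}X^{1-\delta_1+\varepsilon}\big).$$
This is (1.5) with $\delta=\delta_1/22$. The value of $\delta_0$ in Lemma 1 shows that $\delta\ge\exp(-c/\eta)$. $\square$

## 4. The proof of Theorem 2

Let $f\ne g$. By Theorem 1, the formula
$$\frac{L(s,f\times g)}{\zeta(2s)}=s\int_1^\infty S(x)\,x^{-s-1}\,dx$$
remains valid for $\sigma>1-\delta$. We use $S(x)\ll x^{1+\varepsilon}T^\varepsilon$ for $x\le T^{1+\eta}$, and (1.5) for larger $x$. Since $\zeta(2s)\ll1$ for $\sigma\ge\frac78$, we obtain (1.6). $\square$

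For part (a) of the Corollary, take $\eta=\frac16$ and $\sigma_0=1-\frac12\delta$. When $\sigma_0\le\sigma<1$, the exponent in (1.6) is $\frac76(1-\sigma)+\varepsilon$, which suffices. When $\frac12<\sigma<\sigma_0$, we apply the Phragmén–Lindelöf principle between (1.4) and the line $\Re s=\sigma_0$.

For part (b), apply Theorem 2 with $\eta/4$ in place of $\eta$, and define $\sigma_0$ accordingly. Since $C\ge T^{2+\eta}$, there is a $\delta'>0$ such that
$$L(\sigma_0+it,f\times g)\ll(1+|t|)\,C^{\frac12(1-\sigma_0)-\delta'}.$$
The functional equation of (1.2) then gives
$$L(1-\sigma_0+it,f\times g)\ll(1+|t|)^A\,C^{\frac12\sigma_0-\delta'}.$$
The mean of the two exponents of $C$ is $\frac14-\delta'$. Another application of the Phragmén–Lindelöf principle completes the proof. $\square$

## 5. The length of the sum

The condition $X\ge T^{1+\eta}$ enters through (3.1). The frequencies in (3.6) can be as small as $X/Q^2$, and we need them to exceed $T$. We also need $Q$ to be a positive power of $X$, since the progressions must be sparse for Lemma 2 to apply. These two requirements meet at $X=T$, which is thus the limit of the method.

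There is also an obstacle that does not depend on the method. For $f=g$ we have $C\asymp T^2$. If (1.5) held for $X\ge T^{1-\eta}$ with some $\eta>0$, the argument of Section 4, with the pole removed, would give a subconvex bound for $\zeta(s)L(s,\mathrm{sym}^2f)$ in the spectral or weight aspect. Hence the exponent $1$ in Theorem 1 cannot be lowered for all pairs without solving the subconvexity problem for the symmetric square.
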